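\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Polylogarithmic estimates for full discrete maximal functions associated with ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the full discrete Hardy--Littlewood maximal operator of any axis-parallel ellipsoid has norm at most $C_p(\log d)^{80/p}$ on $\ell^p(\Z^d)$, for every $1<p<\infty$ and with no condition on the semi-axes. Apart from the value of the exponent, this matches the lower bound $c_p(\log d)^{1/p}$ of Bourgain, Mirek, Stein, and Wr\'obel. We also show that for ellipsoids in general position the norm can be as large as $c\,d^{1/(3p)}$. The upper bound develops the saddle-point comparison with normalized discrete Gaussians that Hormozi, Niksi\'nski, and Wr\'obel introduced for Euclidean balls. Here the comparison is made in about $\log d$ complex variables, after an exceptional set of coordinates has been split off.
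\end{abstract}

\section{Introduction}

\subsection{Statement of the results}

Let $Q$ be a positive definite quadratic form on $\R^d$. For $t\in\R$ put
\[
 \B_t=\{x\in\Z^d:\ Q(x)\le t\},\qquad F(t)=|\B_t|.
\]
For $f:\Z^d\to\C$, $t\ge0$, and $\T\subset[0,\infty)$, we consider
\[
 \M_tf(x)=\frac1{F(t)}\sum_{y\in\B_t}f(x-y),\qquad
 \M_\T f=\sup_{t\in\T}|\M_tf|,\qquad \M_*=\M_{[0,\infty)}.
\]
The form is \emph{diagonal}, and its ellipsoids are axis-parallel, if
\[
 Q(x)=\lambda_1x_1^2+\dots+\lambda_dx_d^2,\qquad \lambda_j>0.
\]
Let $\mathcal D_p(d)$ be the supremum of $\|\M_*\|_{\ell^p(\Z^d)\to\ell^p(\Z^d)}$ over all diagonal forms.

When all the $\lambda_j$ are equal, the norm of $\M_*$ is bounded independently of $d$, by a recent theorem of Hormozi, Niksi\'nski, and Wr\'obel \cite{HNW}. An arbitrarily small perturbation of the coefficients can destroy this property. Bourgain, Mirek, Stein, and Wr\'obel \cite[Theorem~2]{BMSWcubes} proved that $\mathcal D_p(d)$ grows, and their example gives
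\begin{equation}\label{eq:BMSW}
 \mathcal D_p(d)\ge\tfrac13\lfloor\log_2d\rfloor^{1/p}.
\end{equation}
This leaves open whether the loss for such ellipsoids is logarithmic in nature or can reach a power of $d$. Our main result decides this.

\begin{theorem}\label{thm:main}
For every $1<p<\infty$ there is a constant $C_p$ such that, for every $d\ge2$, every diagonal form $Q$, and every $f\in\ell^p(\Z^d)$,
\[
 \|\M_*f\|_{\ell^p(\Z^d)}\le C_p(\log d)^{80/p}\|f\|_{\ell^p(\Z^d)}.
\]
\end{theorem}

\noindent We do not determine the exact power of the logarithm. The number $80$ is certainly wasteful, and we do not know whether it can be replaced by $1$. The following consequence, however, is sharp. It follows from \eqref{eq:BMSW} and from interpolating the case $p=2$ of Theorem~\ref{thm:main} with the trivial bound on $\ell^\infty$.

\begin{corollary}
Let $(p_d)$ be a sequence in $[2,\infty)$. Then $\sup_d\mathcal D_{p_d}(d)<\infty$ if and only if $\liminf_{d\to\infty}p_d/\log\log d>0$.
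\end{corollary}

Our second result shows that the position of the axes is essential.

\begin{theorem}\label{thm:general}
There is an absolute constant $c>0$ such that for every $d\ge1$ some positive definite form on $\R^d$ satisfies
\[
 \|\M_*\|_{\ell^p(\Z^d)\to\ell^p(\Z^d)}\ge c\,d^{1/(3p)},\qquad 1<p<\infty.
\]
\end{theorem}

\subsection{A brief history}

On $\R^d$, Stein's theorem \cite{Stein82,SS} bounds the maximal function over Euclidean balls on $L^p$, $p>1$, uniformly in $d$. A linear change of variables transfers it to every ellipsoid. On $\Z^d$ this change of variables is not available.

The discrete theory began with \cite{BMSWcubes}, which treats cubes for $p>3/2$; the remaining exponents were obtained in \cite{MSWcubes}. For Euclidean balls, dyadic radii were handled in \cite{BMSWballs} and small radii in \cite{NW}. Mirek, Szarek, and Wr\'obel \cite{MSWgauss} proved dimension-free bounds for normalized discrete Gaussians. The full result for balls was deduced from these bounds in \cite{HNW}; see Jin and Su \cite{JS} for a closely related proof. Niksi\'nski \cite{Nik} obtained partial results for general $1$-symmetric bodies. All these dimension-free theorems concern kernels that are invariant under permutations of the coordinates.

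Much less is known for ellipsoids. If the $\lambda_j$ are all comparable to $1$, the comparison principle \cite[Theorem~1]{BMSWcubes} controls the range $t\ge Cd^3$. The function $F$ doubles $O(d\log d)$ times below this range, which yields the bound $C_p(d\log d)^{1/p}$. We know of no earlier upper bound smaller than a power of $d$, even for the ellipsoids used in \cite{BMSWcubes}.

\subsection{Our methods and the structure of the paper}

Throughout the paper
\[
 L=\lceil100\log d\rceil .
\]
The key idea of \cite{HNW} is to express an average over a ball, by the saddle-point method, through normalized discrete Gaussians with a complex parameter. These depend analytically on the parameter, so one family of Gaussians controls many radii at once. The next proposition is the form that this idea takes for ellipsoids. Given a partition $\{1,\dots,d\}=J'\cup J''$, we write $\M''$ for the averages in the variables $J''$ that are defined by $Q''=\sum_{j\in J''}\lambda_jx_j^2$.

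\begin{proposition}\label{prop:main}
Fix $1<p\le2$. Let $d\ge d_0(p)$, let $Q$ be diagonal, and let $T>0$. Then $[T,2T]$ is a union of $O(L^7)$ sets $\T$, for each of which there exist
\begin{enumerate}
\item a partition $\{1,\dots,d\}=J'\cup J''$ and a number $S\ge0$;
\item an integer $D\le L+1$ and operators $\G_z$, for $z\in\C^D$ with $|z|\le L^{-3}$, which act in the variables $J'$ by convolution with truncated normalized discrete Gaussians with complex coefficients;
\item kernels $R_t\ge0$, for $t\in\T$, with $\|R_t\|_1\le d^{-10}$,
\end{enumerate}
such that, with $\G_*f=\sup_z|\G_zf|$,
\begin{equation}\label{eq:norms}
 \|\G_*\|_{p\to p}\le C,\qquad \|\M''_{[0,S]}\|_{p\to p}\le C_pL^{64},
\end{equation}
and
\begin{equation}\label{eq:domination}
 \M_tf\le CL^7\,\G_*\big(\M''_{[0,S]}f\big)+R_t*f,\qquad t\in\T,\quad f\ge0.
\end{equation}
\end{proposition}

The semi-axes may occupy arbitrarily many scales, so we also need to pass from one interval $[T,2T]$ to all radii.

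\begin{proposition}\label{prop:local}
Let $1<p_0<p<\infty$ and $d\ge2$. For every diagonal form,
\[
 \|\M_*\|_{p\to p}\le C_{p_0,p}\log d\ \sup_{T>0}\|\M_{[T,2T]}\|_{p_0\to p_0}.
\]
\end{proposition}

\begin{remark}
Proposition~\ref{prop:local} is proved by the random martingale method of Naor and Tao \cite{NT}. Their localization theorem assumes a microdoubling condition at all radii. In our setting the constant in that condition can be of order $d$, so we give the argument in full.
\end{remark}

\begin{remark}
The proof uses neither the main theorem of \cite{HNW} nor the Gaussian maximal theorem of \cite{MSWgauss}. If the $\lambda_j$ take only $k$ distinct values, then \cite[Theorem~1]{HNW} and \eqref{eq:compose} below give the dimension-free bound $C_p^k$.
\end{remark}

We now describe the proof of Proposition~\ref{prop:main}. In \cite{HNW} the form takes integer values. Cauchy's formula then extracts the ball from a generating function, and only the frequencies near $0$ and $(\frac12,\dots,\frac12)$ matter. For arbitrary $\lambda_j$ the important frequencies depend on the arithmetic of the coefficients. Moreover, $F$ may grow by a factor of order $d$ on an arbitrarily short interval, so the cutoff $Q\le t$ cannot be smoothed at any scale chosen in advance.

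We avoid the arithmetic as follows. Choose $\beta$ so that $t$ is a median of $Q$ under the Gaussian $e^{-\beta Q}/Z(\beta)$, and consider the normalizing factor
\[
 \Psi(s)=Z(\beta)^{-1}e^{-\beta s}F(s).
\]
Sort the coordinates into at most $L$ groups according to the integer part of $\beta\lambda_j$, and move the extreme members of each group to $J''$. On the remaining coordinates, $Q$ is a linear function of a vector $X$ with at most $L+1$ components: one integer for each group, and one real number which records the deviations inside the groups. A double counting argument shows that $\Psi$ is stable under the shifts of $t$ produced by moderate changes of $X$. The extreme members are what provides stability in the real component.

Averaging over these shifts costs only a power of $L$. It turns the sharp cutoff into a positive combination of Gaussian windows $\exp(-|X-\gamma|^2/2\Delta^2)$. Each window has its own saddle point in $\R^D$, and is an average of normalized Gaussians whose parameters lie in a small ball of $\C^D$. Cauchy's estimates on this ball take the place of the finite differences used in \cite{HNW}. The coordinates in $J''$ are handled by a crude count of scales. They are responsible for the growth in \eqref{eq:BMSW}.

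Theorem~\ref{thm:main} is proved in Section~\ref{sec:diag}. Section~\ref{sec:general}, which is independent of it, contains the lower bounds.

\subsection{Notation}

\begin{enumerate}
\item We write $\|f\|_p$ for the norm in $\ell^p(\Z^d)$ and $\|\cdot\|_{p\to p}$ for operator norms. The cardinality of a finite set $E$ is $|E|$.
\item For $z\in\C^D$, $|z|$ is the Euclidean norm, $|z|_1$ and $|z|_\infty$ are the $\ell^1$ and $\ell^\infty$ norms, and $z\cdot v=\sum_jz_jv_j$.
\item The constants $c,C>0$, and those implicit in $\lesssim$, $\asymp$, and $O(\cdot)$, are absolute unless a subscript says otherwise.
\item Given a partition $J'\cup J''$, we write $x=(x',x'')$. One or two primes mark the objects built from the corresponding part of $Q$. An operator in some of the variables acts on $\Z^d$ with the others frozen, which does not change its norm. If there are no variables, it is the identity.
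\item \emph{Halving} an integer $k$ means replacing it by $k/2$ rounded toward zero. This map is at most three-to-one and divides $k^2$ by at least $4$.
\end{enumerate}

\section{Axis-parallel ellipsoids}\label{sec:diag}

In this section $Q$ is diagonal. It suffices to consider $f\ge0$.

\subsection{Proof of Theorem~\ref{thm:main}, assuming Propositions~\ref{prop:main} and \ref{prop:local}}

We begin with a standard reduction to finitely many radii.

\begin{lemma}\label{lem:count}
Let $0\le T\le T'$, and let $m$ be an integer with $F(T')\le2^mF(T)$. There is a set $\T_0\subset[T,T']$ of at most $m+1$ radii such that $\M_{[T,T']}f\le2\M_{\T_0}f$. In particular, $\|\M_{[T,T']}\|_{p\to p}\le2(m+1)$. If $T'=2T$, one can take $m=2d$.
\end{lemma}

\begin{proof}
Group the radii by the value of $\lfloor\log_2(F(t)/F(T))\rfloor$, and keep from each group one radius for which $\B_t$ is largest. Halving all the coordinates shows that $F(4T)\le3^dF(T)$, which gives the last claim.
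\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $1<p\le2$ and $d\ge d_0(p)$. We apply \eqref{eq:domination} to the at most $2d+1$ radii given by Lemma~\ref{lem:count}. Summing over the sets $\T$ and over the error terms, we get
\[
 \|\M_{[T,2T]}\|_{p\to p}\lesssim_pL^7\cdot L^7\cdot L^{64}+d\cdot d^{-10}\lesssim L^{78}.
\]
For $d<d_0(p)$ the same bound follows from Lemma~\ref{lem:count} alone. Since it holds for every $p\in(1,2]$, Proposition~\ref{prop:local} gives $\|\M_*\|_{p\to p}\lesssim_pL^{79}$ in that range. For arbitrary $p>1$, we use this estimate with the exponent $\min\{p,80/79\}$ and interpolate with $\ell^\infty$.
\end{proof}

\subsection{Splitting of the variables and localization of the radii}

\begin{lemma}\label{lem:split}
Fix a partition $J'\cup J''$ and $S\ge0$. There are numbers $s_i\ge0$ and sets $E_i$, each of the form $\B''_s$ with $0\le s\le S$, such that for all real $t$ and $s$,
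\begin{equation}\label{eq:split}
 \one_{\B_t}(x)\one_{\{Q''\le S\}}(x'')\le\sum_i\one_{\B'_{t-s_i}}(x')\one_{E_i}(x''),
 \qquad \sum_{i:\,s_i\le s}|E_i|\le4F''(s).
\end{equation}
\end{lemma}

\begin{proof}
For $i\ge0$ let $s_i$ be the least $s\ge0$ with $F''(s)\ge2^i$. If there is none, put $s_i=\infty$ and omit this index from the sums. Set
\[
 E_i=\{x'':\ Q''(x'')<s_{i+1},\ Q''(x'')\le S\},
\]
so that $1\le|E_i|<2^{i+1}$. The first inequality follows by choosing $i$ with $s_i\le Q''(x'')<s_{i+1}$. The second holds because $s_i\le s$ implies $2^i\le F''(s)$.
\end{proof}

Summing the second inequality in \eqref{eq:split} over $x'$, with $s=t-Q'(x')$, we obtain
\begin{equation}\label{eq:mass}
 \sum_iF'(t-s_i)|E_i|\le4F(t).
\end{equation}
Together with the first inequality, this gives
\begin{equation}\label{eq:compose}
 \M_{[0,S]}f\le4\,\M'_{[0,S]}\big(\M''_{[0,S]}f\big).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
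Denote the supremum on the right-hand side by $\Lambda$, and note that $\Lambda\ge1$. By Marcinkiewicz interpolation with $\ell^\infty$, it is enough to show that $\M_*$ is of weak type $(p_0,p_0)$ with constant $O(\Lambda\log d)$. We may assume that $\lambda_1=\min_j\lambda_j=1$. The radii $t<1$ give the identity, and $[1,2d^3]$ is covered by $O(\log d)$ dyadic intervals.

For the larger radii we claim that
\begin{equation}\label{eq:micro}
 F(t^+)\le33F(t),\qquad\text{where } t^+=(1+d^{-3})t,\quad t\ge d^3.
\end{equation}
Let $J'=\{2,\dots,d\}$ and $t^-=(1-\frac1{4d})t$. For fixed $x'$, at most $4\sqrt{t/d^3}$ integers $x_1$ satisfy $t<Q(x)\le t^+$. Therefore
\[
 F(t^+)-F(t)\le4\sqrt{t/d^3}\,F'(t^+).
\]
If $t^-<Q'(x')\le t^+$, then halving the coordinate with the largest $\lambda_jx_j^2$ gives a point with $Q'\le(1-\frac3{4d})t^+\le t^-$. This map is at most $3d$-to-one, so $F'(t^+)\le4dF'(t^-)$. Finally, $F(t)\ge\sqrt{t/(4d)}\,F'(t^-)$. These three inequalities prove \eqref{eq:micro}.

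Divide the dyadic intervals $[T,2T]$ with $T\ge d^3$ into $O(\log d)$ families, in each of which consecutive left endpoints have ratio at least $2^{12}d^9$. By monotone convergence, it suffices to prove a weak-type bound $O(\Lambda)$ for finitely many intervals from one family. Let their left endpoints be $T_1<\dots<T_N$.

Put $\ell_{m,j}=1$ if $m=0$ or $\lambda_j>4T_m$. Otherwise let $\ell_{m,j}$ be the least power of two that is at least $4d\sqrt{4T_m/\lambda_j}$. Let $\mathcal P_m$ be the standard partition of $\Z^d$ into boxes with sides $\ell_{m,j}$, translated by a random vector. This vector is the same for all $m$ and is uniform in a box with sides $\ell_{N,j}$. The partitions become coarser as $m$ increases. Call $x$ \emph{$m$-central} if $x+\B_{4T_m}$ lies in one box of $\mathcal P_m$. For given $x$ and $m$, this happens with probability at least $1/2$.

Let $f_m$ be the conditional expectation of $f$ with respect to $\mathcal P_m$. If $x$ and $y$ lie in one box of $\mathcal P_{m-1}$, then $Q(x-y)\le T_m/(9d^6)$. Hence, for $t\in[T_m,2T_m]$, every such box that meets $x+\B_t$ is contained in $x+\B_{t^+}$. By \eqref{eq:micro},
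\begin{equation}\label{eq:tomart}
 \M_{[T_m,2T_m]}f\le33\,\M_{[T_m,4T_m]}f_{m-1}.
\end{equation}

Fix $\alpha>0$, and set
\[
 O_m=\Big\{\max_{m\le k\le N}f_k>\alpha\Big\},\qquad h_m=f_{m-1}\one_{O_{m-1}\setminus O_m}.
\]
The set $O_m$ is a union of boxes of $\mathcal P_m$. The sets $O_{m-1}\setminus O_m$ are disjoint, and each is a union of boxes of $\mathcal P_{m-1}$. Jensen's inequality thus gives
\[
 |O_0|\le\alpha^{-p_0}\|f\|_{p_0}^{p_0},\qquad \sum_{m=1}^N\|h_m\|_{p_0}^{p_0}\le\|f\|_{p_0}^{p_0}.
\]
If $x\notin O_0$ is $m$-central, then $x+\B_{4T_m}$ misses $O_m$, so $f_{m-1}\le\alpha+h_m$ on this set. By \eqref{eq:tomart}, any $x$ with $\max_m\M_{[T_m,2T_m]}f(x)>66\alpha$ therefore belongs, with probability at least $1/2$, to
\[
 O_0\cup\bigcup_{m=1}^N\{\M_{[T_m,4T_m]}h_m>\alpha\}.
\]
This random set always has at most $(1+(2\Lambda)^{p_0})\alpha^{-p_0}\|f\|_{p_0}^{p_0}$ elements. Taking expectations completes the proof.
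\end{proof}

Proposition~\ref{prop:local} and Lemma~\ref{lem:count}, together with the classical case $d=1$, give the crude estimate
\begin{equation}\label{eq:crude}
 \mathcal D_p(d)\lesssim_pd\log(2d).
\end{equation}
We shall apply it in dimensions that are at most a power of $L$. In the rest of this section $d$ is large.

\subsection{The saddle-point parameter}

For $\ell>0$ let $\vartheta(\ell)=\sum_{k\in\Z}e^{-\ell k^2}$. We have $\vartheta(\ell)\asymp\max\{1,\ell^{-1/2}\}$, and $\vartheta(\ell)-1\lesssim e^{-\ell}$ for $\ell\ge1$. For $\beta>0$ define
\[
 Z(\beta)=\prod_{j=1}^d\vartheta(\beta\lambda_j),\qquad
 g_\beta(x)=\frac{e^{-\beta Q(x)}}{Z(\beta)},\qquad
 \Psi_\beta(s)=\frac{e^{-\beta s}F(s)}{Z(\beta)}.
\]
We regard $g_\beta$ as a probability measure, under which the coordinates are independent. Since $g_\beta\ge e^{-\beta s}/Z(\beta)$ on $\B_s$, we have $\Psi_\beta\le1$. The mean of $\exp(\beta\lambda_jx_j^2/2)$ is $\vartheta(\beta\lambda_j/2)/\vartheta(\beta\lambda_j)\lesssim1$. Consequently, the mean of $\beta Q$ is $O(d)$, and
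\begin{equation}\label{eq:tail}
 g_\beta\big\{\max_j\beta\lambda_jx_j^2>\tau\big\}\lesssim de^{-\tau/2},\qquad\tau>0.
\end{equation}

\begin{lemma}\label{lem:beta}
For every $t\ge\min_j\lambda_j$ there is $\beta=\beta(t)$ such that
\[
 1\lesssim\beta t\lesssim d,\qquad \Psi_\beta(t)\ge d^{-6}.
\]
\end{lemma}

\begin{proof}
The quantity $g_\beta(\B_t)$ is continuous in $\beta$. It tends to $0$ as $\beta\to0$ and to $1$ as $\beta\to\infty$. Choose $\beta$ with $g_\beta(\B_t)=1/2$. Markov's inequality gives $\beta t\lesssim d$. If $\lambda_j\le t$, then
\[
 \tfrac12\le3\sqrt{t/\lambda_j}\,/\,\vartheta(\beta\lambda_j)\lesssim\sqrt{\beta t}.
\]

Let $x$ and $y$ be independent with law $g_\beta$. For $0\le i\le d$, let $x^{(i)}$ take its first $i$ coordinates from $y$ and the others from $x$. Each $x^{(i)}$ has law $g_\beta$. By \eqref{eq:tail}, with probability at least $1/8$ we have $Q(x)\le t<Q(y)$ and $\beta\lambda_jy_j^2\le4\log d$ for all $j$. On this event some $i<d$ satisfies $Q(x^{(i)})\le t<Q(x^{(i+1)})$, and then $\beta(t-Q(x^{(i)}))\le4\log d$. Hence
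\[
 g_\beta\{0\le\beta(t-Q)\le4\log d\}\ge\frac1{8d}.
\]
As $\Psi_\beta(t)$ is the mean of $e^{-\beta(t-Q)}\one_{\B_t}$, it is at least $d^{-5}/8$.
\end{proof}

\subsection{Stability of the normalizing factor}

In this subsection we assume that $1\le\beta\le1+L^{-6}$, write $\Psi=\Psi_\beta$, and put
\[
 \eps=L^{-7},\qquad A=L^{30}.
\]
We measure the cost of a shift $y\in\R$ by
\[
 \kappa(y)=\sup_{s\in\R}\ \log\frac{\Psi(s+y)+d^{-20}}{\Psi(s)+d^{-20}}.
\]
The definition and the monotonicity of $F$ show that
\begin{equation}\label{eq:kappa}
 \kappa(y_1+y_2)\le\kappa(y_1)+\kappa(y_2),\qquad \kappa(-y)\le2y\quad\text{for }y\ge0.
\end{equation}

Cheap shifts come from changing one coordinate. Let
\[
 r_j=\lceil\lambda_j^{-1/2}\rceil,\qquad U_j=\{k\in\Z:\ r_j\le k\le(1+\eps)r_j\}.
\]
A \emph{move} at $j$ replaces $x_j\in U_j$ by $x_j-r_j$. If $\lambda_j\ge1$, then $U_j=\{1\}$ and the move lowers $Q$ by exactly $\lambda_j$. If $\lambda_j<1$, then $\lambda_jr_j^2\in[1,4]$ and a move lowers $Q$ by an amount between $\lambda_jr_j^2$ and $(1+2\eps)\lambda_jr_j^2$. Since $|U_j|\ge\eps r_j$, we also have
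\begin{equation}\label{eq:U}
 g_\beta\{x_j\in U_j\}\gtrsim
 \begin{cases}\eps,&\lambda_j<1,\\ e^{-\lambda_j},&1\le\lambda_j\le L+1.\end{cases}
\end{equation}

\begin{lemma}\label{lem:moves}
Let $J$ be a set of coordinates and let $0\le a\le b\le a+9\eps$. Suppose that every move at every $j\in J$ lowers $Q$ by an amount in $[a,b]$, and that
\[
 m:=\sum_{j\in J}g_\beta\{x_j\in U_j\}\ge L\eps^{-2}.
\]
Then $\kappa(a)\lesssim\eps$ and $\kappa(-b)\lesssim\eps$.
\end{lemma}

\begin{proof}
Let $N(x)$ and $\widetilde N(x)$ count the indices $j\in J$ with $x_j\in U_j$ and $x_j\in U_j-r_j$, respectively. Their means are $m$ and $\widetilde m$, where $e^{\beta a}m\le\widetilde m\le e^{\beta b}m$. Call $x$ \emph{typical} if $|N(x)-m|\le\eps m$ and $|\widetilde N(x)-\widetilde m|\le\eps\widetilde m$. By Chernoff's inequality, the other points have measure at most $\zeta:=4e^{-L/3}$. Thus, for every $s$, at most $\zeta Z(\beta)e^{\beta s}$ of them lie in $\B_s$.

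Performing a move and undoing it are injective operations on pairs $(x,j)$. Therefore
\[
 \sum_{x\in\B_{s+a}}N(x)\le\sum_{x\in\B_s}\widetilde N(x),\qquad
 \sum_{x\in\B_{s-b}}\widetilde N(x)\le\sum_{x\in\B_s}N(x).
\]
We keep only the typical points on the left, use $N,\widetilde N\le d$ for the other points on the right, and divide by $Z(\beta)e^{\beta s}$. This gives
\begin{align*}
 (1-\eps)\,m\,e^{\beta a}\big(\Psi(s+a)-\zeta\big)&\le(1+\eps)\,\widetilde m\,\Psi(s)+d\zeta,\\
 (1-\eps)\,\widetilde m\,e^{-\beta b}\big(\Psi(s-b)-\zeta\big)&\le(1+\eps)\,m\,\Psi(s)+d\zeta.
\end{align*}
Hence $\Psi(s+a)$ and $\Psi(s-b)$ are both at most $(1+C\eps)\Psi(s)+Cd\zeta$. It remains to note that $Cd\zeta\le\eps d^{-20}$.
\end{proof}

We can now choose the partition. The \emph{weight} of a set $I$ of coordinates is $\sum_{j\in I}e^{-\lambda_j}$.

\begin{lemma}\label{lem:structure}
There are a partition $J'\cup J''$, an integer $1\le D\le L+1$, a vector $\theta\in\R^D$, and vectors $v_j\in\Gamma:=\Z^{D-1}\times\R$ for $j\in J'$, none of which depends on $\beta\in[1,1+L^{-6}]$, such that:
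\begin{enumerate}
\item[(a)] $|\theta|\le L^2$, and for $j\in J'$ we have $\theta\cdot v_j=\lambda_j$ and $|v_j|\le2\lambda_j$;
\item[(b)] fewer than $A$ indices in $J''$ have $\lambda_j<1$, and the other indices in $J''$ have total weight at most $4LA$;
\item[(c)] $\kappa(\theta\cdot\gamma)\lesssim1$ for every $\gamma\in\Gamma$ with $|\gamma|_1\le1/\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
We shall use the following consequence of \eqref{eq:kappa}. Suppose that $\eta>0$, that $h,h'\in[\eta,5]$, and that $\kappa(h),\kappa(-h')\lesssim\eps$. Then
\begin{equation}\label{eq:walk}
 \kappa(y)\lesssim1\qquad\text{for }|y|\le2\eta/\eps.
\end{equation}
Indeed, $y$ can be written as $kh-y'$ or $-kh'-y'$, with an integer $0\le k\le2/\eps+1$ and $0\le y'\le5$.

Suppose first that at least $A$ indices have $\lambda_j<1$. For at least $\eps A/3$ of them, $\lambda_jr_j^2$ lies in one interval $[a,a+\eps]\subset[1,4]$. By \eqref{eq:U}, these indices satisfy $m\gtrsim\eps^2A=L^2\eps^{-2}$. Lemma~\ref{lem:moves} applies with $b=a+9\eps$, so \eqref{eq:walk} holds with $\eta=1$. We take $J''=\emptyset$, $D=1$, $\theta=1$, and $v_j=\lambda_j$.

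Suppose now that fewer than $A$ indices have $\lambda_j<1$. For $1\le n\le L$ let $I_n=\{j:n\le\lambda_j<n+1\}$, and call $n$ \emph{heavy} if $I_n$ has weight at least $3A+2$. For heavy $n$, order $I_n$ by the size of $\lambda_j$ and cut it into consecutive parts $I_n^-,I_n^0,I_n^+$. We do this so that the outer parts have weights in $[A,A+1]$. The middle part then has weight at least $A$.

Let $J'$ be the union of the middle parts. The indices with $\lambda_j\ge L+1$ have total weight at most $1$, so (b) holds. Let $\eta\in[0,1]$ be the largest diameter of the sets $\{\lambda_j:j\in I_n^0\}$. If no $n$ is heavy, put $\eta=0$.

Let $I$ be one of the sets $I_n^-,I_n^0,I_n^+$. Divide the smallest interval containing $\{\lambda_j:j\in I\}$ into $1/\eps$ closed pieces of equal length. One piece $[a,b]$ carries weight at least $\eps A=L^9\eps^{-2}$. By \eqref{eq:U} and Lemma~\ref{lem:moves}, it satisfies $\kappa(a),\kappa(-b)\lesssim\eps$. Denote the pieces obtained in this way by $[a_n^-,b_n^-]$, $[a_n,b_n]$, and $[a_n^+,b_n^+]$. Note that $b_n-a_n\le\eps\eta$.

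If $\eta>0$, take a heavy $n$ for which the diameter equals $\eta$. The numbers $h=a_n^+-b_n^-$ and $h'=b_n^+-a_n^-$ lie in $[\eta,1]$ and satisfy $\kappa(h),\kappa(-h')\lesssim\eps$. Thus \eqref{eq:walk} holds. It also holds, trivially, if $\eta=0$.

We index the first $D-1$ components of $\R^D$ by the heavy $n$, and denote the corresponding basis vectors by $\mathbf e_n$. Set
\[
 \theta=\big((a_n)_n,\eta\big),\qquad
 v_j=\Big(\mathbf e_n,\frac{\lambda_j-a_n}{\eta}\Big)\quad\text{for }j\in I_n^0,
\]
where the last component of $v_j$ is $0$ if $\eta=0$. Then (a) holds. If $\gamma\in\Gamma$ and $|\gamma|_1\le1/\eps$, then
\[
 \theta\cdot\gamma=\sum_{\gamma_n>0}\gamma_na_n+\sum_{\gamma_n<0}|\gamma_n|(-b_n)+y,
 \qquad |y|\le\eta+\eta/\eps,
\]
where the sums run over heavy $n$. Now (c) follows from \eqref{eq:kappa} and \eqref{eq:walk}.
\end{proof}

\subsection{Bounds for Gaussians at complex arguments}\label{ssec:complex}

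This subsection and the next concern the following setting. Let $|J|\le d$ and $1\le D\le L+1$. For $j\in J$, let $\mu_j$ be a finitely supported probability measure on $\Z$ which is even and nonincreasing on $\{0,1,2,\dots\}$. Let $V_j:\Z\to\R^D$ be even, with $|V_j|\le2L$ on the support of $\mu_j$. Put $\nu=\bigotimes_j\mu_j$ and $X(x)=\sum_jV_j(x_j)$. With $\delta=L^{-3}$, define
\[
 \nu_z=\frac{e^{z\cdot X}\,\nu}{\sum_xe^{z\cdot X(x)}\nu(x)},\qquad
 \G_zf=\nu_z*f,\qquad \G_*f=\sup_{z\in\C^D,\ |z|\le\delta}|\G_zf|.
\]
The measure $\nu_z$ is defined for every real $z$. The next proof shows that it is also defined for complex $z$ with $|z|\le1/(20L)$. Its interpolation step follows Stein's proof that symmetric diffusion semigroups are analytic on $L^p$ \cite[Chapter~III]{SteinTopics}.

\begin{lemma}\label{lem:complex}
If $1<p\le2$ and $d\ge d_0(p)$, then $\|\G_*\|_{p\to p}\le C$.
\end{lemma}

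\begin{proof}
Let $|z|\le1/(20L)$, so that $|z\cdot V_j|\le1/10$. Then $\nu_z$ is the product of even measures $\mu_{j,z}=(1+\omega_j)\mu_j$ of total mass $1$, where $|\omega_j|\le1/3$.

Each $\mu_j$ is a convex combination of uniform measures on symmetric intervals. The Fourier transforms of these are normalized Dirichlet kernels, which are at least $-1/2$. So $w:=1-\widehat{\mu_j}(\xi)$ lies in $[0,3/2]$. Moreover,
\[
 1-\widehat{\mu_{j,z}}(\xi)=\sum_k\mu_j(k)(1+\omega_j(k))(1-\cos2\pi k\xi)
\]
differs from $w$ by at most $w/3$. Hence $|\widehat{\mu_{j,z}}(\xi)|\le|1-w|+w/3\le1$, and $\G_z$ is a contraction on $\ell^2$. For real $z$ it is also a contraction on $\ell^1$.

Let $\rho=1/(40L)$, and let $z=a+iu$ with $a,u\in\R^D$, $u\ne0$, and $|z|<\rho$. Consider the family $\zeta\mapsto\G_{a+\zeta u/|u|}$ on the half-disc $|\zeta|\le\rho$, $\operatorname{Im}\zeta\ge0$. Its kernels have a fixed finite support and are bounded and holomorphic in $\zeta$. It is contractive on $\ell^1$ along the diameter and on $\ell^2$ along the arc. We map the half-disc conformally onto a strip and apply Stein's interpolation theorem \cite{Stein56}. It shows that $\G_z$ is a contraction on $\ell^q$, where $1/q=1-\sigma/2$ and $\sigma\lesssim|u|/\rho$ is the harmonic measure of the arc at $i|u|$. If $|z|\le c_p/L$ with $c_p$ small, then $q\le p$, and so $\|\G_z\|_{p\to p}\le1$.

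Write $\G_z=\sum_\alpha z^\alpha\G^{(\alpha)}$. Cauchy's estimates on the polydisc of radius $\rho_1=c_p/(L\sqrt D)$ give $\|\G^{(\alpha)}\|_{p\to p}\le\rho_1^{-|\alpha|_1}$. Therefore
\[
 \|\G_*\|_{p\to p}\le\sum_\alpha(\delta/\rho_1)^{|\alpha|_1}=(1-\delta/\rho_1)^{-D}\le C,
\]
because $D\delta/\rho_1\lesssim_pL^{-1/2}$.
\end{proof}

\subsection{Saddle-point analysis of a Gaussian window}

We keep the setting of Section~\ref{ssec:complex} and put $\Delta=L^5$.

\begin{lemma}\label{lem:window}
Let $b,\gamma\in\R^D$ with $|b|\le\delta/3$, and let
\[
 W_\gamma(x)=\exp\Big(-\frac{|X(x)-\gamma|^2}{2\Delta^2}\Big)\nu_b(x).
\]
Then either $\|W_\gamma\|_1\le e^{-L^4/18}$, or $W_\gamma*f\le2\|W_\gamma\|_1\,\G_*f$ for all $f\ge0$.
\end{lemma}

\begin{proof}
The function
\[
 \phi(a)=\log\sum_xe^{a\cdot X(x)}\nu_b(x)+\frac{\Delta^2}2|a|^2-a\cdot\gamma,\qquad a\in\R^D,
\]
has Hessian at least $\Delta^2\operatorname{Id}$ and vanishes at $0$. Let $a$ be its minimum point. Then $\phi(a)\le-\Delta^2|a|^2/2$. The equation $\nabla\phi(a)=0$ says that $\overline X:=\gamma-\Delta^2a$ is the mean of $X$ under $\nu_{b+a}$. Completing the square, we get
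\[
 W_\gamma=e^{\phi(a)}W,\qquad W:=\exp\Big(-\frac{|X-\overline X|^2}{2\Delta^2}\Big)\nu_{b+a}.
\]
If $|a|>\delta/3$, the first alternative holds. We therefore assume that $|a|\le\delta/3$ and prove the second one for $W$.

Let $u$ be a centered Gaussian vector in $\R^D$ with covariance $\Delta^{-2}\operatorname{Id}$. Then
\begin{equation}\label{eq:fourier}
 W=\E\big[e^{iu\cdot(X-\overline X)}\big]\nu_{b+a},\qquad
 \|W\|_1=\E\,\Phi(u),
\end{equation}
where $\Phi$ is the characteristic function of $X-\overline X$ under $\nu_{b+a}$. Let $q(u)$ be the variance of $u\cdot X$ under this measure. The vector $X-\overline X$ is a sum of independent centered vectors of length at most $4L$. Expanding the logarithm of each factor of $\Phi$, we find that
\begin{equation}\label{eq:Phi}
 \Big|\log\Phi(u)+\frac{q(u)}2\Big|\le CL\delta\,q(u),\qquad|u|\le\delta.
\end{equation}

Let $\tau_1,\dots,\tau_D\in[0,d]$ be the eigenvalues of the quadratic form $q/\Delta^2$, and put
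\[
 \mathcal I=\E e^{-q(u)/2}=\prod_{k=1}^D(1+\tau_k)^{-1/2}\ge e^{-L^2}.
\]
For $0<\sigma\le1$ we have $\E e^{-\sigma q(u)/2}=\prod_k(1+\sigma\tau_k)^{-1/2}\le\sigma^{-D/2}\mathcal I$. We use this with $\sigma=1-2CL\delta$. Since $DL\delta\lesssim1/L$, estimate \eqref{eq:Phi} gives
\[
 \E\big[|\Phi(u)-e^{-q(u)/2}|\,\one_{\{|u|\le\delta/3\}}\big]
 \le\E e^{-\sigma q(u)/2}-\mathcal I\le\frac{\mathcal I}{10}.
\]
Also, $\PP(|u|>\delta/3)\le2^{D/2}e^{-L^4/36}\le\mathcal I/10$. It follows from \eqref{eq:fourier} that $\|W\|_1\ge\frac7{10}\mathcal I$.

For $|u|\le\delta/3$ we have $e^{iu\cdot(X-\overline X)}\nu_{b+a}=\Phi(u)\nu_{b+a+iu}$ and $|b+a+iu|\le\delta$. For all other $u$, this kernel has modulus $\nu_{b+a}$. Hence, for $f\ge0$,
\[
 W*f\le\Big(\E\big[|\Phi(u)|\one_{\{|u|\le\delta/3\}}\big]+\PP(|u|>\delta/3)\Big)\G_*f
 \le\tfrac{12}{10}\,\mathcal I\,\G_*f\le2\|W\|_1\,\G_*f.\qedhere
\]
\end{proof}

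\subsection{Gaussian domination of the averages -- proof of Proposition~\ref{prop:main}}

\begin{proof}
The radii $t<\min_j\lambda_j$ give the identity. They form one set $\T$, for which we take $J'=\emptyset$ and $S=0$. For the other $t\in[T,2T]$, the parameter $\beta(t)$ of Lemma~\ref{lem:beta} lies in $[c/T,Cd/T]$. We cover this interval by $O(L^7)$ intervals of the form $[\beta_0,(1+L^{-6})\beta_0]$, and let $\T$ be the set of radii that correspond to one of them. After multiplying $Q$ and $t$ by $\beta_0$, we may assume that $\beta_0=1$.

\medskip\noindent\emph{Step 1: the operators.}
Take $J',J'',D,\theta$, and $v_j$ from Lemma~\ref{lem:structure}. Set
\[
 S=L^{33},\qquad \Omega'=\{x':\ \lambda_jx_j^2\le L\text{ for all }j\in J'\}.
\]
We apply Section~\ref{ssec:complex} with $J=J'$, with $V_j(k)=k^2v_j$, and with $\nu$ equal to $g'_1$ conditioned on $\Omega'$. By Lemma~\ref{lem:structure}(a) its hypotheses hold, $X$ takes values in $\Gamma$, and $\theta\cdot X=Q'$. Lemma~\ref{lem:complex} gives the first bound in \eqref{eq:norms}.

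For the second bound, divide $J''$ into the indices with $\lambda_j<1$ and the rest. By Lemma~\ref{lem:structure}(b) and \eqref{eq:crude}, the maximal operator of the first part has norm $O_p(L^{31})$. The ellipsoid of the second part at level $S$ contains at most
\[
 e^S\prod_{j\in J'',\ \lambda_j\ge1}\vartheta(\lambda_j)\le e^{S+CLA}\le e^{2S}
\]
lattice points. By Lemma~\ref{lem:count}, its maximal operator over $[0,S]$ has norm $O(L^{33})$. Now \eqref{eq:compose} completes the proof of \eqref{eq:norms}.

\medskip\noindent\emph{Step 2: smoothing the cutoff.}
Fix $t\in\T$, and write $\beta=\beta(t)$ and $\Psi=\Psi_\beta$. We equip $\Gamma$ with the product of counting and Lebesgue measure. Let $\xi$ be a random element of $\Gamma$ with density $c_\Delta^{-1}e^{-|\gamma|^2/2\Delta^2}$, where $c_\Delta\ge1$ is the normalizing constant. Put $Y=\theta\cdot\xi$.

The components of $\xi$ are independent and symmetric, and satisfy $\E\exp(\xi_k^2/4\Delta^2)\lesssim1$. Hence
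\begin{equation}\label{eq:xi}
 \PP(|\xi|_1>1/\eps)\lesssim Le^{-L^2/16}\le d^{-20},\qquad \E Y^2\lesssim\Delta^2|\theta|^2\le L^{14}.
\end{equation}
By Poisson summation, the characteristic function $\varphi$ of $Y$ is nonnegative. By \eqref{eq:xi}, $\varphi(u)\ge1/2$ for $|u|\le cL^{-7}$. Since $Y$ is symmetric, we obtain
\begin{equation}\label{eq:Y}
 2\,\PP(0\le Y\le1)\ge\E(1-|Y|)_+
 =\frac1{2\pi}\int_\R\Big(\frac{\sin(u/2)}{u/2}\Big)^2\varphi(u)\,du\gtrsim L^{-7}.
\end{equation}

Let $\chi(s)=e^{-\beta s}\one_{[0,\infty)}(s)$, and define
\[
 K(x)=Z(\beta)^{-1}\,\E\big[e^{-\beta(t+Y)}\one_{\B_{t+Y}}(x)\big]
 =g_\beta(x)\,\E\chi\big(t+Y-Q(x)\big).
\]
From \eqref{eq:Y} we get
\begin{equation}\label{eq:MK}
 \M_tf\lesssim L^7\,\Psi(t)^{-1}K*f.
\end{equation}
On the other hand, Lemma~\ref{lem:structure}(c), estimate \eqref{eq:xi}, and the bounds $\Psi\le1$ and $\Psi(t)\ge d^{-6}$ give
\begin{equation}\label{eq:Kmass}
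 \|K\|_1=\E\Psi(t+Y)\lesssim\Psi(t)+d^{-20}\lesssim\Psi(t).
\end{equation}

\medskip\noindent\emph{Step 3: separating the exceptional coordinates.}
Let $\Omega$ be the set of $x$ such that $\lambda_jx_j^2\le L$ for all $j$ and at most $L^{32}$ of the coordinates in $J''$ are nonzero. On $\Omega$ we have $Q''\le S$. By Lemma~\ref{lem:structure}(b), the number of nonzero coordinates in $J''$ has mean $O(L^{31})$ under $g_\beta$. Chernoff's inequality and \eqref{eq:tail} give $g_\beta(\Omega^c)\le d^{-20}$. As $K\le g_\beta$, we have
\begin{equation}\label{eq:outside}
 \|K\one_{\Omega^c}\|_1\le d^{-20}.
\end{equation}

Take $s_i$ and $E_i$ from Lemma~\ref{lem:split}, and set
\[
 H_s(x')=g'_\beta(x')\one_{\Omega'}(x')\,\E\chi\big(s+Y-Q'(x')\big),\qquad
 \pi_i=\frac{|E_i|e^{-\beta s_i}}{Z''(\beta)}.
\]
We apply \eqref{eq:split} and \eqref{eq:mass} at the radius $t+Y$, multiply by $Z(\beta)^{-1}e^{-\beta(t+Y)}$, and take expectations. This yields
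\begin{equation}\label{eq:Ksplit}
 K\one_\Omega\le\sum_i\pi_i\,H_{t-s_i}\otimes\frac{\one_{E_i}}{|E_i|},\qquad
 \sum_i\pi_i\|H_{t-s_i}\|_1\le4\|K\|_1.
\end{equation}
Integrating the second inequality in \eqref{eq:split} against $\beta e^{-\beta s}\,ds$ shows also that $\sum_i\pi_i\le4$.

\medskip\noindent\emph{Step 4: decomposition into windows.}
Let $b=-(\beta-1)\theta$. Then $|b|\le L^{-4}\le\delta/3$ and $g'_\beta\one_{\Omega'}=g'_\beta(\Omega')\,\nu_b$. Since $Q'=\theta\cdot X$ and $X\in\Gamma$, the substitution $\gamma=X-\xi$ gives
\[
 H_s=\frac{g'_\beta(\Omega')}{c_\Delta}\int_\Gamma\chi(s-\theta\cdot\gamma)\,W_\gamma\,d\gamma,
\]
with $W_\gamma$ as in Lemma~\ref{lem:window}.

Two parts of this integral are negligible. On $\Omega'$ we have $|X|\le2Ld\le d^2/2$, so by \eqref{eq:xi} the region $|\gamma|_\infty>d^2$ contributes a kernel of mass $O(d^{-20})$. The rest of $\Gamma$ has measure at most $(3d^2)^D\le e^{LD}$. The points $\gamma$ in it that satisfy the first alternative of Lemma~\ref{lem:window} thus contribute mass at most $e^{LD-L^4/18}\le d^{-20}$. All other $\gamma$ satisfy the second alternative. Consequently, for every $s$ there is a kernel $H_s^\flat\ge0$ such that
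\begin{equation}\label{eq:H}
 \|H_s^\flat\|_1\lesssim d^{-20},\qquad
 0\le H_s-H_s^\flat,\qquad
 (H_s-H_s^\flat)*h\le2\|H_s\|_1\,\G_*h\quad\text{for all }h\ge0.
\end{equation}

\medskip\noindent\emph{Step 5: conclusion.}
The average of $f$ over $E_i$ in the variables $J''$ is at most $h:=\M''_{[0,S]}f$. Combining \eqref{eq:outside}, \eqref{eq:Ksplit}, and \eqref{eq:H}, we obtain
\[
 K*f\le8\|K\|_1\,\G_*h+K^\flat*f,
\]
where the kernel
\[
 K^\flat=K\one_{\Omega^c}+\sum_i\pi_i\,H_{t-s_i}^\flat\otimes\frac{\one_{E_i}}{|E_i|}
\]
has mass $O(d^{-20})$. By \eqref{eq:MK} and \eqref{eq:Kmass}, this proves \eqref{eq:domination} with $R_t=CL^7d^6K^\flat$. For large $d$ we have $\|R_t\|_1\le d^{-10}$, as required.
\end{proof}

\section{General ellipsoids}\label{sec:general}

Both lower bounds rest on the following observation, which isolates the mechanism behind \cite[Theorem~2]{BMSWcubes}.

\begin{lemma}\label{lem:test}
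Let $\phi:\Z^d\to(\Z/2\Z)^m$ be a surjective homomorphism. Suppose that for each $1\le i\le m$ there is a radius $t_i$ such that $\phi$ maps at least a third of $\B_{t_i}$ to the $i$th basis vector. Then $\|\M_*\|_{p\to p}\ge\frac13m^{1/p}$.
\end{lemma}

\begin{proof}
Let $f$ be the indicator of $\ker\phi\cap[-N,N]^d$. If $\phi(x)$ is the $i$th basis vector and $x-\B_{t_i}\subset[-N,N]^d$, then $\M_{t_i}f(x)\ge1/3$. All fibers of $\phi$ have the same density, so it suffices to let $N\to\infty$.
\end{proof}

To recover \eqref{eq:BMSW}, take $1\le\lambda_1<\dots<\lambda_d<2$. Then $\B_{\lambda_k}=\{0,\pm\mathbf e_1,\dots,\pm\mathbf e_k\}$. For $1\le i\le\log_2d$, put $t_i=\lambda_{2^i}$ and send $\mathbf e_j$ to the $i$th basis vector when $2^{i-1}<j\le2^i$. Send the remaining $\mathbf e_j$ to zero.

For Theorem~\ref{thm:general} we need lattices with very many shortest vectors, all lying outside one sublattice of index two. Related objects are known in complexity theory as locally dense lattices \cite{Mic}. We adapt the Reed--Solomon construction of Bennett and Peikert \cite{BP}.

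\begin{proof}[Proof of Theorem~\ref{thm:general}]
Since $\|\M_*\|_{p\to p}\ge1$, we may assume that $d$ is large. Let $h=\lfloor(d/6)^{1/3}\rfloor$, and choose a prime $n\in[8h^2,16h^2]$. For $j\in\mathbb F_n$ put $b_j=(j,j^2,\dots,j^h)\in\mathbb F_n^h$. By the pigeonhole principle, some $\sigma\in\mathbb F_n^h$ equals $\sum_{j\in P}b_j$ for at least
\[
 \binom n{2h}n^{-h}\ge\Big(\frac n{4h^2}\Big)^h\ge2^h
\]
sets $P\subset\mathbb F_n$ of size $2h$. For $I\subset\mathbb F_n$, let $\mathcal F_I$ be the family of those sets $P$ that are contained in $I$. Define
\[
 \Lambda_I=\Big\{x\in\Z^I:\ y(x):=\frac1{2h}\sum_jx_j\in\Z,\quad\sum_jx_jb_j=y(x)\,\sigma\Big\}.
\]
This lattice contains $2hn\,\Z^I$, so it has rank $|I|$.

Let $x\in\Lambda_I$ be nonzero. If $y(x)=0$, the positive and negative parts of $x$ define distinct multisets in $\mathbb F_n$ of the same size and with the same first $h$ power sums. By Newton's identities their size exceeds $h$, so $|x|^2\ge|x|_1\ge2h+2$. If $y(x)\ne0$, then $|x|^2\ge|x|_1\ge2h|y(x)|$. It follows that the nonzero vectors with $|x|^2<2h+1$ are exactly $\pm\one_P$ for $P\in\mathcal F_I$. They all have $|x|^2=2h$ and $y(x)=\pm1$.

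Next we adjust the number of these vectors. Applying the case $y(x)=0$ to $\one_P-\one_{P'}$, we see that distinct members of $\mathcal F_I$ share fewer than $h$ elements. Suppose that $|\mathcal F_I|\ge2$, and let $w_j$ be the proportion of members that contain $j$. Then $\sum_jw_j=2h$. The sum $\sum_jw_j^2$ is the average of $|P\cap P'|$ over all ordered pairs, so it is at most $3h/2$. Hence $0<w_j\le3/4$ for some $j$. Deleting this $j$ from $I$ decreases $|\mathcal F_I|$, but by a factor of at most $4$. Repeating the deletion, we find for every $1\le i\le m:=\lfloor h/3\rfloor$ a set $I_i$ with
\[
 8^i\le|\mathcal F_{I_i}|<4\cdot8^i.
\]

On $\Lambda_{I_1}\oplus\dots\oplus\Lambda_{I_m}$ consider the form
\[
 Q(x)=\sum_{i=1}^m\Big(1+\frac i{4hm}\Big)|x^{(i)}|^2.
\]
This lattice has rank at most $mn\le d$. We add copies of $\Z$, each with the form $(2h+1)k^2$, until the rank is $d$, and identify the result with $\Z^d$ by choosing a basis. Let
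\[
 \phi(x)=\big(y(x^{(i)})\bmod2\big)_{i=1}^m,\qquad t_i=2h\Big(1+\frac i{4hm}\Big)<2h+1.
\]
The set $\B_{t_i}$ consists of the origin and the shortest vectors of the first $i$ summands. The $i$th summand contributes at least $2\cdot8^i$ points, and $\phi$ maps all of them to the $i$th basis vector. The number of other points is at most $1+8\sum_{1\le k<i}8^k\le2\cdot8^i$. Lemma~\ref{lem:test} now gives $\|\M_*\|_{p\to p}\ge\frac13m^{1/p}\ge c\,d^{1/(3p)}$.
\end{proof}

\end{document}
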